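\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\diam}{diam}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rates of mixing at a cubic tangency]{Area preserving diffeomorphisms with a cubic tangency mix exponentially fast for almost every parameter, but not for all}
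\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rate of mixing of the $C^\infty$ area preserving diffeomorphisms of the two-torus obtained from a hyperbolic automorphism by creating a cubic heteroclinic tangency, as in the bifurcation considered by Enrich. Correlations always decay like $e^{-c\sqrt n}$ or faster, and the exponent $1/2$ is attained at an explicit resonant parameter. For almost every parameter they decay exponentially, although no map in the family is Anosov. The proof rests on a first return tower and on an exclusion of parameters which loses nothing from one scale to the next.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The bifurcation of Enrich}

There are two classical ways for an Anosov diffeomorphism of $\TT^2$ to lose uniform hyperbolicity without changing its topological dynamics. In the first, a periodic point becomes neutral, as in Katok's example \cite{Ka}. Mixing then slows down to a polynomial rate, see \cite{LM,PSS} for area preserving maps.

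In the second, all periodic points stay hyperbolic, but the unstable manifold of one of them acquires a cubic tangency with the stable manifold of another. This bifurcation was studied by Enrich \cite{En} and by Bonatti, D\'iaz and Vuillemin \cite{BDV}, and later in \cite{CE,Gog}. Enrich constructed such maps on the boundary of the set of Anosov diffeomorphisms. He proved that they are Bernoulli for their unique SRB measure, and that on the two-torus they can be chosen to preserve area. This leaves the problem of finding {\it how fast these area preserving maps mix.} To our knowledge, no rate has been obtained, and exponential mixing has been neither proved nor excluded for any of them.

\subsection{Rates of mixing and two consequences}

We solve this problem for the basic model of the bifurcation, in which a linear automorphism is composed with an area preserving map supported near a heteroclinic point. The models come in families $f_t$, where $t$ is the aspect ratio of the support. Our main result, Theorem~\ref{main}, says that the answer depends on $t$. Correlations are $O(e^{-c\sqrt n})$ for every $t$, they are $O(e^{-cn})$ for almost every $t$, and they are at least $e^{-C\sqrt n}$ under an explicit resonance condition.

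The first consequence (Corollary~\ref{cor1}) is that {\it a smooth area preserving diffeomorphism of $\TT^2$ can mix exponentially fast without being Anosov.} Exponential mixing is known to imply the Bernoulli property \cite{DKR}, and non-Anosov examples are available in higher dimension (see \cite{JZ} for a recent one). The second consequence (Corollary~\ref{cor2}) is that {\it there is a smooth area preserving diffeomorphism whose rate of mixing is exactly stretched exponential.}

Here is the mechanism. An orbit passing at distance $r$ from the tangency spends a time of order $\log(1/r)$ near the two saddles, and the expansion gained there may be cancelled at the tangency. At the resonant parameter such passages can be repeated indefinitely. An orbit then wastes $n$ units of time by making $\sqrt n$ passages of duration $\sqrt n$. For typical $t$ we show that the time wasted along {\it any} orbit segment is paid for by expansion elsewhere on that segment, up to a multiple of its longest excursion (Proposition~\ref{dioph}).

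This last statement resembles the results of Fayad--Krikorian \cite{FK} and Avila--Roblin \cite{AR} on products of a hyperbolic matrix and a typical rotation. Excluding parameters separately at each scale would lose a logarithm, which we cannot afford, so we carry a weighted count of words through all the scales. We also use Young towers \cite{Y1,Y2} and a growth lemma in the manner of Chernov and Zhang \cite{CZ}.

\section{The main theorem and its two corollaries}

\subsection{The family $f_t$}\label{family}

Let $A\in SL_2(\ZZ)$ have eigenvalues $\lambda>1$ and $1/\lambda$, and two distinct fixed points $p,q\in\TT^2$. (The square of the cat map will do.) We use linear coordinates $(u,s)$ in which $A(u,s)=(\lambda u,s/\lambda)$ and the area is $du\,ds$. Fix a heteroclinic point
\begin{equation}\label{O}
O=p+(\xi,0)=q+(0,\eta)\,,\qquad \xi\eta\neq0\,.
\end{equation}

Let $R=(R_1,R_2)$ be a $C^\infty$ area preserving diffeomorphism of $\RR^2$, equal to the identity outside a compact set. We call $R$ {\it admissible} if
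\begin{equation}\label{adm}
R(0)=0\,,\qquad \partial_uR_1(0)=0\,,\qquad
\inf_{z\ne0}\frac{\partial_uR_1(z)}{\min\{1,|z|^2\}}>0\,.
\end{equation}
Then $\partial_uR_1(z)=O(|z|^2)$ and $b:=\partial_sR_1(0)\neq0$.

Fix an admissible $R$ and a compact interval $T\subset(0,\infty)$. For small $\epsilon>0$ and $t\in T$, transport $R$ to the torus by the chart
\begin{equation}\label{chart}
(u,s)\longmapsto O+(\epsilon tu,\ \epsilon s/t)\,,
\end{equation}
and extend it by the identity. Call the result $R_t$, and set
$$f_t=R_t\circ A\,.$$
The orbit of $O$ meets the support of $R_t$ only once. By \eqref{adm}, the unstable manifold of $p$ and the stable manifold of $q$ have a cubic tangency at $O$. In particular, $f_t$ is not Anosov.

Throughout, $K$ denotes constants which depend only on $A$, $O$, $R$ and $T$, and $x\asymp y$ means $x/K\le y\le Kx$. The constants $C,c>0$ may also depend on $\epsilon$ and $t$.

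\subsection{The return map $G$ and its symbols}

Choose a periodic orbit of $A$ other than $p$ and $q$. Take a Markov partition into parallelograms whose stable and unstable boundaries $\Sigma^s$ and $\Sigma^u$ lie on the invariant manifolds of this orbit.\footnote{Apply the construction of \cite{AW} to a power of $A$ fixing a point of the orbit, and refine the partition by its first images under $A$.} For large $k$, the component $\Pi$ of $\TT^2\setminus(A^{-k}\Sigma^s\cup A^k\Sigma^u)$ containing $O$ is a Markov rectangle of diameter at most $K\lambda^{-k}$. Its boundary is at distance at least $\lambda^{-k}/K$ from $O$, because $A^kO\to q\notin\Sigma^s$ and $A^{-k}O\to p\notin\Sigma^u$. So we can choose $k$, with $\lambda^{-k}\asymp\epsilon$, such that all the $R_t$ are supported in $\Pi$. In the chart \eqref{chart}, we have $\Pi=I^u\times I^s$, with sides of length $\asymp1$.

Let $G$ be the first return map of $A$ to $\Pi$. The first return map of $f_t$ is then $F=R\circ G$. By the Markov property, $G$ has countably many affine branches $G_e$, and we call their labels $e$ {\it symbols.} The branch $G_e$ has return time $n_e$. It maps a strip $I_e\times I^s$ onto a strip crossing $\Pi$ horizontally. Since $A$ is a mixing finite Markov chain for the area,
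\begin{equation}\label{rettail}
\gcd\{n_e\}=1\,,\qquad \sum_{n_e\ge m}|I_e|\le Ce^{-cm}\,.
\end{equation}

By \eqref{O}, the equality $A^n(O+(u,s))=O+(u_+,s_+)$ means that
\begin{equation}\label{return}
u_+=\lambda^nu-\xi-v_u\,,\qquad s_+=\lambda^{-n}(s+\eta)-v_s
\end{equation}
for some vector $(v_u,v_s)$ in $\Gamma:=p-q+\ZZ^2$. Thus, in the chart \eqref{chart},
\begin{equation}\label{branch}
G_e(u,s)=\bigl(\lambda^{n_e}(u-x_e/t),\ \lambda^{-n_e}s+ty_e\bigr)\,,
\end{equation}
where $\epsilon x_e=\lambda^{-n_e}(v_u+\xi)$ and $\epsilon y_e=\lambda^{-n_e}\eta-v_s$ do not depend on $t$. Put
$$\alpha_e=|x_e|\le K\,,\qquad \beta_e=|y_e|\le K\,,\qquad
\Lambda_e=\lambda^{n_e}\alpha_e\beta_e\,.$$
The product $v_uv_s$ is proportional to the integral quadratic form $\det(v,Av)$, which has no nontrivial rational zero. So $|v_uv_s|\ge c_0>0$ on $\Gamma$ and on $\ZZ^2\setminus\{0\}$. Set
$$M=c_0/(4\epsilon^2)\,,\qquad \theta=M^{-1/2}\,.$$
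We always take $\epsilon$ so small that $M$ is large compared with the constants $K$.

\begin{lemma}\label{symbols}
For every symbol, $\Lambda_e\ge M$. We have $|u|\asymp\alpha_e$ on the domain of $G_e$ and $|s|\asymp\beta_e$ on its image. In addition,
\begin{align}
\label{deep}&\sum_{\min\{\alpha_e,\beta_e\}\le r}|I_e|\le Kr\,,\\
\label{summable}&\sum_e\Lambda_e^{-2}(1+|\log\alpha_e|)^{-2}(1+|\log\beta_e|)^{-2}<\infty\,.
\end{align}
\end{lemma}

\begin{proof}
Since $O$ is not periodic, $\min n_e\to\infty$ as $\epsilon\to0$. Hence $v_s$ and $\lambda^{-n_e}v_u$ tend to zero, uniformly in $e$. As $|v_uv_s|\ge c_0$, both $|v_u|$ and $\lambda^{n_e}|v_s|$ tend to infinity. So $|v_u+\xi|\ge|v_u|/2$ and $|v_s-\lambda^{-n_e}\eta|\ge|v_s|/2$, which gives $\Lambda_e\ge M$. It follows that $\lambda^{-n_e}\le K\min\{\alpha_e,\beta_e\}/M$, and \eqref{branch} gives the second claim. This implies \eqref{deep}, because $G$ preserves area.

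Two distinct symbols with the same return time $n$ satisfy $|x_e-x_{e'}||y_e-y_{e'}|\ge\lambda^{-n}$. So, if $n_e$ and the integer parts of $\log\alpha_e$ and $\log\beta_e$ are prescribed, there are at most $C\Lambda_e$ possible symbols. Summing the geometric series in $n_e$, and then over the two integer parts, gives \eqref{summable}.
\end{proof}

\subsection{Statement of results}

With integrals taken with respect to area, put\footnote{By mollification, the theorem holds with other constants for any H\"older norm in place of the Lipschitz norm.}
$$\Cor_t(n)=\sup_{\|\varphi\|_{Lip},\,\|\psi\|_{Lip}\le1}
\Bigl|\int\varphi\cdot(\psi\circ f_t^n)-\int\varphi\int\psi\Bigr|\,.$$

\begin{theorem}[Rates of mixing at a cubic tangency]\label{main}
Fix $A$, $O$, an admissible $R$, and $T$ as in \S\ref{family}. If $\epsilon>0$ is small enough, then:
\begin{enumerate}
\item[(i)] For every $t\in T$ there are $C,c>0$ with $\Cor_t(n)\le Ce^{-c\sqrt n}$ for all $n\ge1$.
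\item[(ii)] For Lebesgue almost every $t\in T$ there are $C,c>0$ with $\Cor_t(n)\le Ce^{-cn}$ for all $n\ge1$.
\item[(iii)] If $\partial_s^2R_1(0)=0$ and $t^2b=\xi/\eta$, there is $C$ with $\Cor_t(n)\ge e^{-C\sqrt n}$ for all $n\ge1$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Exponential mixing without uniform hyperbolicity]\label{cor1}
There is a $C^\infty$ area preserving diffeomorphism of $\TT^2$ which has a heteroclinic tangency and is exponentially mixing.
\end{corollary}

\begin{corollary}[A sharp stretched exponential rate]\label{cor2}
There is a $C^\infty$ area preserving diffeomorphism of $\TT^2$ such that $e^{-C\sqrt n}\le\Cor(n)\le Ce^{-c\sqrt n}$ for all $n\ge1$.
\end{corollary}

\begin{proof}[Proof of Corollaries~\ref{cor1} and~\ref{cor2}]
Let $\omega:[0,\infty)\to[0,\pi/2]$ be smooth, nonincreasing and compactly supported, with $\omega(0)=\pi/2$, $\omega'(0)<0$ and $x|\omega'(x)|\le1/2$. Let $R$ rotate each $z$ about the origin by the angle $\omega(|z|^2)$. Then
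$$\partial_uR_1=\cos\omega+2|\omega'|\,(u^2\sin\omega+us\cos\omega)\ge\tfrac12\cos\omega\,,$$
so $R$ is admissible, and (ii) gives Corollary~\ref{cor1}. This map is odd, so $\partial_s^2R_1(0)=0$, and it has $b=-1$. Its conjugate by $s\mapsto-s$ has $b=1$. Choose the one for which $b$ has the sign of $\xi/\eta$, and apply (i) and (iii) with $t=|\xi/\eta|^{1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We work in the chart \eqref{chart}, except in \S\ref{lower}. A {\it segment} with word $e_0\ldots e_{k-1}$ is a sequence $z_0,\ldots,z_k\in\Pi$ such that $z_{i+1}=G_{e_i}(Rz_i)$. We write
$$z_i=(u_i,s_i)\,,\qquad Rz_i=(u_i',s_i')\,,$$
and we abbreviate $n_{e_i}$ to $n_i$, and so on. The points $Rz_i$ form an orbit of $F$. The {\it junction} $i$ is the place between $e_{i-1}$ and $e_i$. Put
$$r_i=\max\{\beta_{i-1},\alpha_i\}\quad(0<i<k)\,,\qquad
E_i=\lambda^{n_i}|z_i||z_{i+1}|\quad(0\le i<k)\,.$$
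Since $|Rz|\asymp|z|$, Lemma~\ref{symbols} gives
\begin{equation}\label{basic}
|z_i|\ge\alpha_i/K\,,\qquad |z_{i+1}|\ge\beta_i/K\,,\qquad E_i\ge\Lambda_i/K\ge M/K\,.
\end{equation}
We write $\Prob$ for the normalised area on $\Pi$. Under $\Prob$, the symbols $(e_i)_{i\in\ZZ}$ along an orbit form a stationary process.

\subsection{Hyperbolicity of the return map}

A {\it $u$-curve} is a $C^1$ graph in $\Pi$, over an interval of $u$, whose slope satisfies $|\sigma|\le|z|^2/M$ at each point $z$. By \eqref{adm}, the derivative of $R_1$ along a $u$-curve is
\begin{equation}\label{J}
J=\partial_uR_1+\sigma\,\partial_sR_1\asymp|z|^2\,.
\end{equation}
At $z_+=G_e(Rz)$, the image curve has slope
\begin{equation}\label{slope}
\sigma_+=\lambda^{-2n_e}(\partial_uR_2+\sigma\,\partial_sR_2)/J\,.
\end{equation}
By \eqref{basic}, $|\sigma_+|\le K|z_+|^2/M^2$, so the image is again a $u$-curve. If the first curve crosses $\Pi$, then so does its image under each $G_e\circ R$.

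It follows that each word is the word of exactly one segment with prescribed $s_0'\in I^s$ and $u_k\in I^u$. The set of points $Rz_0$ with a given word has area
\begin{equation}\label{area}
\nu(e_0\ldots e_{k-1})=\int_{I^s}\int_{I^u}\ \prod_{0\le i<k}\lambda^{-n_i}\prod_{0<i<k}J_i^{-1}\ du_k\,ds_0'\,,
\end{equation}
where $J_i$ and $\sigma_i$ are given by \eqref{J} and \eqref{slope}, starting from $\sigma_1=0$.

\begin{lemma}\label{compare}
Consider two segments with the same word, for two possibly different parameters in $T$, and denote differences by $\Delta$. Put
$$d_i=\max\{|\Delta u_i'|/\alpha_i,\ |\Delta s_{i+1}|/\beta_i\}\qquad(0\le i<k)\,,$$
and $d_{-1}=\alpha_0|\Delta s_0'|$, $d_k=\beta_{k-1}|\Delta u_k|$. Then
\begin{align}
\label{dz}r_i|\Delta z_i|&\le K(d_{i-1}+d_i)&&(0<i<k)\,,\\
\label{dd}d_i&\le K|\Delta t|+\theta^{i+1}d_{-1}+\theta^{k-i}d_k&&(-1\le i\le k)\,.
\end{align}
\end{lemma}

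\begin{proof}
The mean of $u^2$ over an interval is at least a quarter of its value at either endpoint. So \eqref{adm} gives $|z_i|^2|\Delta u_i|\le K(|\Delta u_i'|+|\Delta s_i|)$. With $|z_i|\ge r_i/K$, this is \eqref{dz}. In particular, for $0\le i<k$,
\begin{equation}\label{cross}
\beta_i|\Delta u_{i+1}|\le K(d_i+d_{i+1})\,,\qquad
\alpha_i|\Delta s_i'|\le K(d_{i-1}+d_i)\,.
\end{equation}
Next, \eqref{branch} reads
\begin{equation}\label{eqs}
u_i'=x_i/t+\lambda^{-n_i}u_{i+1}\,,\qquad s_{i+1}=ty_i+\lambda^{-n_i}s_i'\,.
\end{equation}
Since $\lambda^{-n_i}\le\alpha_i\beta_i/M$, we get $d_i\le K|\Delta t|+\frac\theta4(d_{i-1}+d_{i+1})$. The right hand side of \eqref{dd} satisfies the reverse inequality, and the maximum principle concludes.
\end{proof}

\subsection{A growth lemma}

For a $u$-curve $V$, let $|V|$ be the length of its projection to $I^u$, and put $\ell(V)=|V|\sup_V|z|$. A {\it family} $\GG$ is a countable collection of $u$-curves with weights $w_V\ge0$. It represents the measure which gives mass $w_V$ to $V$, uniformly in $u$. Set
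$$|\GG|=\sum w_V\,,\qquad Z(\GG)=\sum w_V\,\ell(V)^{-1/4}\,,$$
so that $|\GG|\le KZ(\GG)$. For a set $\EE$ of symbols, let $|\EE|=\sum_{e\in\EE}|I_e|$.

\begin{lemma}\label{growth}
The curves of a family $\GG$ can be cut into pieces, each mapped by a single $G_e\circ R$ onto a $u$-curve $V'$. These images form a family $\GG'$ which dominates the image measure piece by piece, and:
\begin{enumerate}
\item[(a)] $|\GG'|\le K|\GG|$ and $Z(\GG')\le K(\theta^{1/2}Z(\GG)+|\GG|)$.
\item[(b)] The curves $V'$ with symbol in $\EE$ have total weight at most $K|\EE|^{1/8}Z(\GG)$.
\item[(c)] There is $\kappa>0$, independent of $\GG$, such that
$$\sum w_{V'}E(V')^\kappa\,\ell(V')^{-1/4}\le CZ(\GG)\,,$$
where $E(V')$ is the supremum of $\lambda^{n_e}|z||G_e(Rz)|$ on the piece.
\end{enumerate}
\end{lemma}

\begin{proof}
First cut each $V$ at the points $u=\pm2^j$, $j\in\ZZ$. On a resulting piece $W$, we have $|z|\ge|W|$, and $|z|$ varies by a factor at most $3$. If $x=|W|/|V|$, then
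$$\sup_V|z|\le\sup_W|z|+2|V|\le\frac3x\sup_W|z|\,,$$
so $\ell(W)\ge x^2\ell(V)/3$. At most four pieces have $x$ in a given dyadic interval. Hence $\sum x^{1/2}\le K$, and this cutting multiplies $Z$ by at most $K$.

Now take one $W$, with weight one, and let $\rho=\sup_W|z|$. By \eqref{J}, the map $R_1$ sends $W$ with bounded distortion onto an interval $I_W$ of length $\asymp\rho^2|W|$. For each $e$ with $x:=|I_W\cap I_e|/|I_W|>0$ we get a curve $V'$, to which we give the weight $Kx$. It satisfies
$$\ell(V')\ge xE(V')\ell(W)/K\,,\qquad M/K\le E(V')\le K\lambda^{n_e}\,.$$
All but at most two of these curves cross $\Pi$, and so have $\ell(V')\ge1/K$. For $0\le\kappa\le1/4$, each of the other two satisfies
$$w_{V'}E(V')^\kappa\ell(V')^{-1/4}\le KM^{\kappa-1/4}\ell(W)^{-1/4}\,.$$
Taking $\kappa=0$ proves (a). Since $|I_W|\ge\ell(W)^2/K$, the weight in (b) is at most
$$K\min\{1,|\EE|/|I_W|\}\le K|\EE|^{1/8}\ell(W)^{-1/4}\,.$$
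Finally, by (b) and \eqref{rettail}, the curves crossing $\Pi$ contribute at most $C\sum_n\lambda^{\kappa n}e^{-cn/8}\ell(W)^{-1/4}$ to (c). The series converges for small $\kappa$.
\end{proof}

The area is an average of horizontal segments crossing $\Pi$, each of which has $Z\le K$. Iterating (c), we find
\begin{equation}\label{moment}
\int(E_0\cdots E_{k-1})^\kappa\,d\Prob\le C^k\,,\qquad k\ge1\,.
\end{equation}

\subsection{Blocks, and the bound for every parameter}

The {\it radius} $m_e$ of a symbol is the largest $m\ge0$ with $\min\{\alpha_e,\beta_e\}\le\theta^{m/6}$, or zero if there is none. By \eqref{deep},
\begin{equation}\label{radius}
|\{e:m_e\ge m\}|\le K\theta^{m/6}\,.
\end{equation}
A symbol of radius $m$ at position $i$ {\it covers} the $2m$ junctions $i-m+1,\ldots,i+m$. A junction is {\it free} if no symbol covers it. From the definitions,
\begin{equation}\label{temper}
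\begin{aligned}
r_i^{-3}&\le\theta^{-(l-i)/2}&&\text{if $i<l$ and junction $l$ is free,}\\
r_i^{-3}&\le\theta^{-i/2}&&\text{if $i>0$ and junction $0$ is free.}
\end{aligned}
\end{equation}

\begin{lemma}\label{cover}
The probability that none of the junctions $1,\ldots,k$ is free is at most $Ce^{-ck}$.
\end{lemma}

\begin{proof}
By \eqref{radius}, the probability that one of them is covered by a symbol of radius at least $k$ is exponentially small. Otherwise, the Vitali covering lemma gives positions $i_1<\cdots<i_h$ in $[-k,2k]$, with radii $m_1,\ldots,m_h\in[1,k)$, which cover disjoint intervals and satisfy $\sum m_j\ge k/6$. There are at most $K^k$ such configurations, and $i_{j+1}-i_j>m_j$ in each.

Fix a configuration, and start from horizontal segments at time $i_1$. At time $i_j$, apply Lemma~\ref{growth} to the current family $\GG$, keeping only the curves whose symbol has radius $m_j$. By (a), (b) and \eqref{radius}, the new family has weight at most $K\theta^{m_j/48}Z(\GG)$, and its $Z$ is at most $KZ(\GG)$. At least $m_j$ further steps lead to time $i_{j+1}$. By (a), the value of $Z$ is then at most $K^{i_{j+1}-i_j}\theta^{m_j/48}Z(\GG)$. So the configuration has probability at most $K^k\theta^{k/288}$. Since $K$ does not depend on $\theta$, the lemma follows.
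\end{proof}

A {\it block} is a word whose symbols cover all its interior junctions and neither of its two ends. By Lemma~\ref{cover}, almost every sequence $(e_i)$ is cut by its free junctions into blocks. Conversely, any concatenation of blocks is cut into these same blocks.

Let $Y\subset\Pi$ be the set, of positive area, where junction $0$ is free. Almost every orbit of $f_t$ enters $\Pi$, hence $Y$. So $f_t$ is the tower over the shift on sequences of blocks, with height
$$\tau(e_0\ldots e_{l-1})=n_0+\cdots+n_{l-1}\,.$$

\begin{lemma}\label{gibbs}
This tower satisfies conditions {\rm(T1)--(T3)} of Appendix~\ref{app}.
\end{lemma}

\begin{proof}
Call a nonempty word a {\it left word} if its symbols do not cover its right end, and define {\it right words} symmetrically. Let $\bw$ be a concatenation of blocks at positions $0,\ldots,l-1$, with $l\ge0$. We claim that, for left words $\ba,\ba'$ and right words $\bb,\bb'$,
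\begin{equation}\label{ratio}
\nu(\ba\bw\bb)\,\nu(\ba'\bw\bb')\le\exp(C\theta^{l/4})\,\nu(\ba'\bw\bb)\,\nu(\ba\bw\bb')\,.
\end{equation}
Use \eqref{area}. Attach an initial value of $s'$ to each of $\ba,\ba'$, and a final value of $u$ to each of $\bb,\bb'$. This defines four segments, and it suffices to compare their integrands. The powers of $\lambda$ cancel. For junctions $i\le l/2$ we pair the segments with the same left word. For $i>l/2$ we pair those with the same right word.

For such a pair put $\delta_i=|\Delta z_i|/r_i^2$ and $\gamma_i=|\Delta\sigma_i|/r_i^2$. By \eqref{J}, \eqref{slope} and $\lambda^{n_i}r_ir_{i+1}\ge M$, we have, inside the common word,
$$|\Delta\log J_i|\le K(\delta_i+\gamma_i)\,,\qquad\gamma_{i+1}\le\theta(\delta_i+\gamma_i)\,.$$
In the first pairing, Lemma~\ref{compare} and \eqref{temper} give $\delta_i\le K\theta^{(l-i)/2}$ for $i<l$, and $\gamma$ vanishes at the first junction. In the second they give $\delta_i\le K\theta^{i/2}$ for $i>0$, and $\gamma_1\le1$ by \eqref{slope}. The sum of all the $|\Delta\log J_i|$ is thus at most $C\theta^{l/4}$. When $l=0$ the factors $J_0$ remain, but these lie between two positive constants since $r_0\ge\theta^{1/6}$. This proves \eqref{ratio}.

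For a concatenation of blocks $\bc$, let $\mu(\bc)$ be the area of the set of points of $Y$ whose first blocks form $\bc$. It is the decreasing limit, as $N\to\infty$, of $\sum\nu(\ba\bc\bb)$ over all left words $\ba$ and right words $\bb$ of length $N$. Summing \eqref{ratio}, we find that $\mu$ satisfies the same inequality, with $\ba,\ba',\bb,\bb'$ now arbitrary, possibly empty, concatenations of blocks. This contains the inequality in (T1).

By \eqref{radius} there is a symbol $e_*$ of radius zero. The case $l=0$ of \eqref{ratio} shows that $\nu(\ba\bb)$ and $\nu(\ba e_*)\nu(e_*\bb)$ are comparable. Using this three times, we get $\nu(\ba\bc\bb)\ge c\,\nu(e_*\bc e_*)\,\nu(\ba\bb)$. So $\mu(\bc)>0$, which completes (T1). The words $e_*$ and $e_*^{m_e}e\,e_*^{m_e}$ are blocks, so (T2) follows from \eqref{rettail}.

Finally, suppose two orbits share a word of length $l$ with free ends. Lemma~\ref{compare} and \eqref{temper} give $|\Delta z_i|\le K\theta^{\min\{i,l-i\}/2}$. Between two visits to $\Pi$ the dynamics is linear and hyperbolic, so the orbits are at distance at most $C(|\Delta z_i|+|\Delta z_{i+1}|)$ there. This is (T3).
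\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
If $\tau>n$, then the block has more than $\sqrt n$ symbols, or one of its first $\sqrt n$ symbols has $n_i>\sqrt n$. By Lemma~\ref{cover} and \eqref{rettail}, this has probability at most $Ce^{-c\sqrt n}$. Apply Proposition~\ref{tower}.
\end{proof}

\subsection{The bound for almost every parameter}

\begin{proposition}[Time is paid for by expansion]\label{dioph}
For almost every $t\in T$ there is $C$ such that every segment satisfies
$$\sum_{i<k}n_i\le C\sum_{i<k}\log E_i+C\max_{i<k}n_i\,.$$
\end{proposition}

\begin{proof}
Call an interior junction of a segment {\it slow} if $|z_i|\le r_i^{3/4}$. Say that it has {\it level} $j$ if
$$\exp(-2^{j+1})<r_i\le\exp(-2^j)\,.$$
The level depends only on the two adjacent symbols. We fix a large $j_0$ and only consider levels $j\ge j_0$. A {\it $j$-word} is a nonempty word with no interior junction of level $\ge j$.

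\smallskip
{\it Step 1: Transversality.} Let $g,g'$ be $j$-words. Suppose that the junction between them has level $j$, that the first symbol of $g$ has $\alpha\le\exp(-2^j)$, and that the last symbol of $g'$ has $\beta\le\exp(-2^j)$. Let $T_j(g,g')$ be the set of $t$ for which some segment with word $gg'$ is slow at that junction. For all other pairs let $T_j(g,g')$ be empty. We claim that
\begin{equation}\label{trans}
\diam T_j(g,g')\le K\exp(-2^{j-1})\,.
\end{equation}

At a slow junction $|u_i'-bs_i|\le K|z_i|^2\le Kr_i^{3/2}$, while $\max\{|u_i'|,|s_i|\}\ge r_i/K$. Therefore
$$\Bigl|\log\frac{u_i'}{bs_i}\Bigr|\le K\exp(-2^{j-1})\,.$$
On the other hand, by \eqref{eqs},
$$\frac{u_i'}{s_i}=\frac{x_i}{t^2y_{i-1}}\cdot\frac{1+\omega_1}{1+\omega_2}\,,\qquad
\omega_1=\frac{tu_{i+1}}{\lambda^{n_i}x_i}\,,\quad
\omega_2=\frac{s_{i-1}'}{\lambda^{n_{i-1}}ty_{i-1}}\,,$$
and $|\omega_1|,|\omega_2|\le K/M$. Compare the segments for two parameters in $T_j(g,g')$. The conditions on the two end symbols and \eqref{dd} bound all the $d$'s by $K(|\Delta t|+\exp(-2^j))$. By \eqref{cross},
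$$|\Delta\omega_1|+|\Delta\omega_2|\le\frac KM\bigl(|\Delta t|+\exp(-2^j)\bigr)\,.$$
Hence $2|\Delta\log t|\le(K/M)|\Delta t|+K\exp(-2^{j-1})$, which gives \eqref{trans}.

\smallskip
{\it Step 2: A weighted count of words.} Let $\DD_j$ be the partition of $T$ into $2^{2^{j-1}}$ equal intervals, and put $B_j=2^{2^{j-4}}$. By \eqref{trans}, the set $T_j(g,g')$ meets at most two intervals of $\DD_j$. Let $\chi_j(g,g')$ be the indicator function of their union. Its mean on any interval of $\DD_{j-1}$ is at most $2B_j^{-4}$.

Let $\pi(e)$ be the summand in \eqref{summable}, multiplied by a constant so that $\sum\pi(e)=1/4$. We define weights $\pi_j$ on $j$-words, depending on $t$. For $j=j_0$ the weight is the product of the $\pi(e)$ over the symbols of the word. A $(j+1)$-word splits uniquely, at its junctions of level $j$, into $j$-words $g_1,\ldots,g_m$, and we set
$$\pi_{j+1}(g_1\ldots g_m)=\prod_{h\le m}\pi_j(g_h)\ \prod_{h<m}2^{-j}\bigl(1+B_j\chi_j(g_h,g_{h+1})\bigr)\,.$$
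As a function of $t$, the weight $\pi_j(g)$ is constant on each interval of $\DD_{j-1}$. Summing over $j$-words, put
$$W_j=\sum_g\pi_j(g)\,,\qquad X_j=B_j^2\sum_{g,g'}\pi_j(g)\pi_j(g')\chi_j(g,g')\,.$$
We have $W_{j_0}\le1/3$. On an interval of $\DD_{j-1}$ where $W_j<\infty$, Markov's inequality shows that $X_j>W_j^2$ for a proportion at most $2B_j^{-2}$ of the parameters. Exclude these parameters. For the others, the matrix
$$H(g,g')=2^{-j}\sqrt{\pi_j(g)\pi_j(g')}\,\bigl(1+B_j\chi_j(g,g')\bigr)$$
has Hilbert--Schmidt norm at most $2^{1-j}W_j$. So, as long as $W_j\le1$,
$$W_{j+1}\le\sum_{m\ge1}\bigl\langle\sqrt{\pi_j},H^{m-1}\sqrt{\pi_j}\bigr\rangle\le\frac{W_j}{1-2^{1-j}W_j}\,.$$
That is, $1/W_{j+1}\ge1/W_j-2^{1-j}$. By induction, $W_j\le1$ for all $j$, outside a proportion $\sum_{j\ge j_0}2B_j^{-2}$ of $T$. This proportion tends to zero as $j_0\to\infty$. So for almost every $t$ there is $j_0$ such that {\it every word has weight at most one.}

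\smallskip
{\it Step 3: Conclusion.} Fix such $t$ and $j_0$, and a segment. Put $S=\sum\log E_i$ and $n_*=\max n_i$. By \eqref{basic}, $k\le S$ and $\sum\log\Lambda_i\le CS$. Also $|\log\alpha_i|$ and $|\log\beta_i|$ are at most $Cn_i$. In particular, if junction $i$ has level $j(i)$, then $2^{j(i)}\le Cn_i$.

A slow junction of level $j$ has $\chi_j=1$, unless it is the first or the last junction of level $\ge j$ in the word. There are at most two such exceptions per level, and the sum of their $2^j$ is at most $Cn_*$. Taking the logarithm of the weight of the word, we obtain
\begin{align*}
\sum_{i\text{ slow},\ j(i)\ge j_0}2^{j(i)}
&\le C\sum_i\log\frac1{\pi(e_i)}+C\sum_{j(i)\ge j_0}j(i)+Cn_*\\
&\le CS+C\sum_i\log n_i+Cn_*\,.
\end{align*}
At the junctions in the left hand sum, $\log(1/|z_i|)\le C2^{j(i)}$. At the other slow junctions, $\log(1/|z_i|)\le C$. At an interior junction which is not slow, \eqref{basic} gives $E_i\ge|z_i|/r_i\ge|z_i|^{-1/3}$. At the two ends, $\log(1/|z_i|)\le Cn_*$. Since $\lambda^{n_i}=E_i/(|z_i||z_{i+1}|)$, we conclude that
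$$\sum n_i\le CS+C\sum\log n_i+Cn_*\,.$$
The middle term is at most $\frac12\sum n_i+C'k$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Let $t$ be as in Proposition~\ref{dioph}, with constant $C_t$. Put $k=\lceil\delta n\rceil$. If $\tau>n$, then one of the following holds: the block has more than $k$ symbols, or $\max_{i<k}n_i>n/(2C_t)$, or $\sum_{i<k}\log E_i>n/(2C_t)$. By Lemma~\ref{cover}, \eqref{rettail} and \eqref{moment}, the total probability is at most
$$Ce^{-ck}+Cke^{-cn/(2C_t)}+C^ke^{-\kappa n/(2C_t)}\,.$$
This is exponentially small in $n$ if $\delta>0$ is small. Apply Proposition~\ref{tower}.
\end{proof}

\subsection{The lower bound at resonance}\label{lower}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
We now use the unscaled coordinates $z=(u,s)$ centred at $O$, and we write $R_t=(P,Q)$. The assumptions give, near the origin,
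$$P(0,s)=(\xi/\eta)s+O(|s|^3)\,,\qquad c|z|^2\le\partial_uP(z)\le C|z|^2\,.$$

We first construct long periodic orbits with bounded multipliers. By \eqref{O}, the vector $(-\xi,\eta)$ belongs to $\Gamma$, hence so does $A^m(-\xi,\eta)$. Put $\rho=\lambda^{-2m}-\lambda^{-m}$. By \eqref{return}, we have $A^{2m}(O+R_tz)=O+z$ as soon as
$$P(z)=\xi\rho+\lambda^{-2m}u\,,\qquad s=\eta\rho+\lambda^{-2m}Q(z)\,.$$
For large $m$, the second equation determines $s$ as a continuous function of $u$. When we substitute it in the first, the terms $\xi\rho$ cancel, and there remains
$$\int_0^u\partial_uP(v,s)\,dv=O\bigl(\lambda^{-3m}+\lambda^{-2m}|u|\bigr)\,.$$
The left hand side has the sign of $u$ and modulus at least $c|u|^3$. By the intermediate value theorem there is a solution with $|z|\le C\lambda^{-m}$.

Let $x_m=O+R_tz$, and let $O'=q-(\xi,0)=p-(0,\eta)$, which is heteroclinic from $q$ to $p$. The point $A^jx_m$ is within $C\lambda^{-m/2}$ of $A^jO$ for $0<j\le m/2$, of $A^{j-m}O'$ for $m/2\le j\le3m/2$, and of $A^{j-2m}O$ for $3m/2\le j<2m$. The closure of the set of all these comparison points does not contain $O$, so it avoids the support of $R_t$ if $\epsilon$ is small. Hence $x_m$ is fixed by $f_t^{2m}$ for all large $m$. The matrix $B=Df_t^{2m}(x_m)$ has trace
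$$\lambda^{2m}\partial_uP(z)+\lambda^{-2m}\partial_sQ(z)=O(1)\,.$$

By the Cayley--Hamilton theorem, $\|B^j\|\le C_1^j\|B\|\le C_1^je^{Cm}$, with $C_1\ge1$ independent of $m$. The norm $|v|_*=\sup_{j\ge0}C_1^{-j}|B^jv|$ is thus within a factor $e^{Cm}$ of the Euclidean norm, and $|Bv|_*\le C_1|v|_*$. The second derivatives of $f_t^{2m}$ are at most $e^{Cm}$. So there is $C_2$ such that
$$|f_t^{2m}(x_m+v)-x_m|_*\le2C_1|v|_*\qquad\text{whenever }|v|_*\le e^{-C_2m}\,.$$

Given $n$, take $m=\lceil\sqrt n\,\rceil+m_0$, with $m_0$ a large constant, and iterate this inequality $\lfloor n/(2m)\rfloor$ times. We find a disc $D$ of radius $\delta=e^{-C\sqrt n}$ about $x_m$ with $\diam f_t^n(D)\le1/10$. Let $\varphi$ be the distance to the complement of $D$, and $\psi$ the distance to $f_t^n(D)$. Then $\varphi\cdot(\psi\circ f_t^n)=0$, while $\int\varphi\int\psi\ge c\delta^3$.
\end{proof}

\begin{remark}[Limits of the method]
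We have not described the null set of exceptional parameters, nor treated nonlinear Anosov maps in place of $A$. The sign condition in \eqref{adm} is essential to the proof: it gives a coding which does not depend on $t$, and with it the transversality \eqref{trans}. Quadratic tangencies destroy this coding. In particular, our argument does not decide whether a $C^\infty$ area preserving diffeomorphism of $\TT^2$ isotopic to the identity can be exponentially mixing.
\end{remark}

\appendix
\section{Correlations for invertible towers}\label{app}

Let $f$ be an invertible map of a compact metric space, preserving a probability measure. Assume that $f$ is isomorphic to the tower, of integrable height $\tau(c_0)$, over a stationary process $(c_j)_{j\in\ZZ}$ with a countable alphabet. Write $\mu$ for the probabilities of words. Assume that, for some $C$ and $\vartheta<1$:
\begin{enumerate}
\item[(T1)] All words have positive probability. For each letter $c$, each word $\bw$ of length $h\ge0$, and all possibly empty words $\bd,\bd'$,
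$$\frac{\mu(c\bw\bd)}{\mu(\bw\bd)}\le\exp(C\vartheta^h)\,\frac{\mu(c\bw\bd')}{\mu(\bw\bd')}\,.$$
\item[(T2)] The values of $\tau$ have greatest common divisor one.
\item[(T3)] Two points on the same floor, with the same $c_j$ for $|j|\le h$, are at distance at most $C\vartheta^h$.
\end{enumerate}
The following is known (see \cite{Y1,KKM}). We recall its reduction to the one-sided case.

\begin{proposition}\label{tower}
If $\mu(\tau>n)\le Ce^{-cn^\gamma}$ with $0<\gamma\le1$, then the correlations of Lipschitz functions are at most $C'e^{-c'n^\gamma}\|\varphi\|_{Lip}\|\psi\|_{Lip}$, for some $C',c'>0$.
\end{proposition}

\begin{proof}
By (T1), the one-sided shift is a Gibbs--Markov map with full branches: the logarithms of the Jacobians of its inverse branches are uniformly Lipschitz for the metric $\vartheta^{\text{separation time}}$. Let $L$ be the transfer operator of the one-sided tower, with respect to its invariant probability. Let $\|\cdot\|$ be the supremum norm plus the largest Lipschitz constant on a floor. Under (T2) and the tail assumption,
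\begin{equation}\label{onesided}
\Bigl\|L^n\phi-\int\phi\Bigr\|_{L^1}\le Ce^{-cn^\gamma}\|\phi\|\,.
\end{equation}
This is due to Young \cite{Y2} for $\gamma=1$. For $\gamma<1$, with no loss in the exponent, see \cite{Gou,KKM}.

By (T1), $\mu(c_1\ldots c_h)\le C^h\prod\mu(c_j)$. Since $x\mapsto x^\gamma$ is subadditive, Markov's inequality bounds by $C^he^{-cm^\gamma}$ the probability of at most $h$ returns to the base in a given time interval of length $m$, for $h\ge1$. Take $h=\lceil\delta m^\gamma\rceil$ with $\delta$ small. Let $\varphi_m$ be the conditional expectation of $\varphi$ given the letters and floors occupied at times $-m,\ldots,m$. By (T3),
$$\|\varphi-\varphi_m\|_{L^1}\le Ce^{-cm^\gamma}\|\varphi\|_{Lip}\,,$$
and similarly for $\psi$. Both $\varphi_m\circ f^m$ and $\psi_m\circ f^m$ are functions on the one-sided tower, and they depend only on the times $0,\ldots,2m$. By bounded distortion, $\|L^{2m}(\varphi_m\circ f^m)\|\le C\sup|\varphi|$. Take $m=\lfloor n/4\rfloor$, and apply \eqref{onesided} for the remaining $n-2m$ iterates.
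\end{proof}

\end{document}
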